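\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{example}{Example}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fosp}{\mathfrak{osp}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
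\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\LAnn}{\operatorname{LAnn}}
\newcommand{\RAnn}{\operatorname{RAnn}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\proof}{\noindent{\it Proof}. }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\centerline{\LARGE \bf On Algebraic Supergroups, Primitive Ideals}
\smallskip
\centerline{\LARGE \bf and their Coadjoint Orbits}

\vskip 1.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the primitive ideals in the enveloping algebras of the
orthosymplectic, exceptional and queer Lie superalgebras, for all
central characters, and we find the nilpotent coadjoint orbit attached
to each of them. Together with the known results for type I, this gives
an explicit classification for all the classical simple Lie
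superalgebras.
\end{abstract}

\section{Introduction}

An elementary system with a continuous symmetry can be described in two
ways. Classically its phase space is a coadjoint orbit of the symmetry
group. In the quantum theory its states span an irreducible
representation, and the observables built from the generators of the
symmetry form the quotient of the enveloping algebra by the kernel of
that representation. These kernels are the {\it primitive ideals}. For
$\mathrm{SU}(2)$ the quotients of finite dimension are the fuzzy spheres
\cite{madore}. The orbit principle of Kirillov and Kostant asks for a
dictionary between the two descriptions. Its algebraic part consists in
listing the primitive ideals and saying which orbit lies under each of
them.

For a complex semisimple Lie algebra this problem was solved between
1977 and 1983. Duflo \cite{du} proved that every primitive ideal is the
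annihilator of a simple highest weight module. Joseph \cite{jo}, Vogan
\cite{vo1,vo2} and Barbasch and Vogan \cite{bv} determined when two
highest weights give the same ideal, and which nilpotent orbit is
attached to it. For the classical series the answer is given by
algorithms on tableaux (see also Ref.~\cite{ga}).

\bigskip

The same questions arise when the symmetry is a supergroup. Fioresi and
Lled\'o \cite{fl} showed that the coadjoint orbits of $\mathrm{SL}_{m|n}$
and $\mathrm{OSp}_{m|n}$ through regular semisimple elements with distinct
eigenvalues are affine supervarieties, and quantized them by quotients of
the enveloping superalgebra. They left open the relation of such
quotients with representation theory. A first requirement for this is to
know all the quotients that act faithfully and irreducibly.

Musson \cite{mu1} extended Duflo's theorem to the classical Lie
superalgebras. What remains is to decide when two highest weight modules
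have the same annihilator. Letzter \cite{le} did this for the
superalgebras of type I, Musson \cite{mu2} for $\fosp_{1|2n}$ and
Mazorchuk \cite{ma} for the queer superalgebra $\fq_2$. Coulembier and
Mazorchuk \cite{cm} treated the generic weights of $\fosp_{M|2n}$ and
$\fq_n$. For the basic classical superalgebras, Coulembier \cite{co}
described all the inclusions between primitive ideals by an order of
Kazhdan--Lusztig type, defined through the homological structure of the
category $\cO$ of the superalgebra (see also Refs.~\cite{cmu,cc}). To our
knowledge, no explicit classification valid for all weights was available
for $\fosp_{M|2n}$ in general, and for $\fq_n$ the problem was open.

In this paper we give such a classification. Our first result (Theorem
\ref{reduction}) holds for every algebraic supergroup whose even part is
connected and reductive. To each simple factor of the even part there
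corresponds a Levi subalgebra, and we prove that every equality between
annihilators is obtained by using each of these Levi subalgebras once.
For a basic classical superalgebra they are, up to a centre, ordinary Lie
algebras or $\fosp_{1|2n}$. The classification then follows from the known
ones and from the rule for odd reflections (Theorem \ref{basic}). No
character of an atypical module is needed. The same Levi subalgebras give
the nilpotent coadjoint orbit of the ideal (Theorem \ref{orbit}). The
related question of Gelfand--Kirillov dimensions is studied in
Ref.~\cite{ji}.

The even part of $\fq_n$ has only one simple factor, so this reduction
says nothing about it, and we need a second argument. We prove that two
weights of $\fq_n$ give the same ideal exactly when they are related by
four explicit moves, each affecting two or three consecutive coordinates
(Theorem \ref{queer}). Every ideal has a normal form, from which its orbit
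can be read. On integer and half integer weights the moves turn out to be
plactic relations of types $B$ and $C$ \cite{lec}.

We classify the ideals as a set. We do not obtain a combinatorial rule for
the strict inclusions between them, and we do not consider the
superalgebras of Cartan type, whose even part is in general not reductive.

The paper is organized as follows. Section \ref{bimodules} collects the
facts on Harish-Chandra bimodules that we need. They are known, and we
include the short proofs. Section \ref{classification} contains the
reduction theorem and its application to the basic classical
superalgebras. In Section \ref{orbits} we compute the coadjoint orbits.
Section \ref{queersection} is devoted to the queer superalgebras.

\section{Primitive ideals and Harish-Chandra bimodules\label{bimodules}}

The ground field is $\C$. Let $G$ be an affine algebraic supergroup whose
reduced group $G_0$ is connected and reductive, and let $\fg=\fg_0+\fg_1$
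be its Lie superalgebra. We write $U=U(\fg)$ and $U_0=U(\fg_0)$. Ideals and
modules are $\Z_2$-graded, and we do not distinguish a simple module from
its parity shift. An ideal is {\it primitive} if it is the annihilator of a
simple module.

We fix a Cartan and a Borel subalgebra $\fh\subset\fb_0$ of $\fg_0$. Let $W$
be the Weyl group, $\rho_0$ the half sum of the positive roots of $\fg_0$,
and $w\cdot\kappa=w(\kappa+\rho_0)-\rho_0$. Let $P\subset\fh^*$ be the group
of weights of the finite dimensional semisimple $\fg_0$-modules. The Verma
module of $\fg_0$ with highest weight $\kappa$ is $\Delta(\kappa)$, and its
central character is $\chi_\kappa$. We call $\kappa$ {\it dominant} if none
of the numbers $\langle\kappa+\rho_0,\alpha^\vee\rangle$, for $\alpha$ a
positive root of $\fg_0$, is a negative integer, and {\it regular} if none
of them is zero.

\subsection{Highest weight modules}

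\begin{definition}
The category $\cO$ consists of the $\fg$-modules whose restriction to
$\fg_0$ lies in the Bernstein--Gelfand--Gelfand category $\cO(\fg_0)$. The set
of its simple objects is denoted by $\Irr\cO$.
\end{definition}

The objects of $\cO$ have finite length. The simple ones are the simple
highest weight modules for any Borel subalgebra of $\fg$ with even part
$\fb_0$.

Let $\eta\in\fh$ have integer eigenvalues on $\fg$, nonnegative on $\fb_0$.
The sign of the eigenvalue gives a decomposition $\fg=\fu^-+\fl+\fu$. The
eigenvalues of $\eta$ on $L\in\Irr\cO$ differ by integers and are bounded
above. We call the largest one the {\it level} of $L$, and its eigenspace
$L^\eta$ the {\it top} of $L$. By the Poincar\'e--Birkhoff--Witt theorem
$L^\eta$ is a simple $\fl$-module. The next lemma is standard (compare
Ref.~\cite{cm}).

\begin{lemma}\label{lift}
The ideal $\Ann_U L$ is determined by $\Ann_{U(\fl)}L^\eta$.
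\end{lemma}

\proof Let $p:U\to U(\fl)$ be the projection along $\fu^-U+U\fu$. For
$a\in U$ and $v\in L^\eta$, the component of $av$ in $L^\eta$ is $p(a)v$. The
module $L$ is generated by $L^\eta$ and by any nonzero homogeneous vector.
Hence a homogeneous $x$ annihilates $L$ if and only if $p(UxU)$ annihilates
$L^\eta$. \qed

\subsection{Harish-Chandra bimodules}

Let $\fk$ be a reductive ideal of $\fg_0$. Let $A$ be an associative
superalgebra with a homomorphism $U(\fk)\to A$, such that the adjoint action
of $\fk$ on $A$ is locally finite and semisimple. For a dominant weight
$\kappa$ of $\fk$ we consider two categories. The first consists of the
$(A,U(\fk))$-bimodules on which the adjoint action of $\fk$ is locally finite
and semisimple, and which are annihilated on the right by $\ker\chi_\kappa$.
The second consists of the $A$-modules which, as $\fk$-modules, are unions of
objects of $\cO(\fk)$ with weights in $\kappa+P$. Here $\Delta(\kappa)$,
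$\chi_\kappa$ and $P$ refer to $\fk$. There are adjoint functors
$$
X\longmapsto X\otimes_{U(\fk)}\Delta(\kappa),\qquad
M\longmapsto\cL(\Delta(\kappa),M),
$$
where $\cL(\Delta(\kappa),M)$ is the space of $\fk$-finite linear maps from
$\Delta(\kappa)$ to $M$.

\begin{theorem}[Bernstein and Gelfand]\label{bg}
The second functor is exact, and the natural map
$X\to\cL(\Delta(\kappa),X\otimes_{U(\fk)}\Delta(\kappa))$ is an isomorphism. In
particular $X$ and $X\otimes_{U(\fk)}\Delta(\kappa)$ have the same annihilator
in $A$. If $\kappa$ is regular, the two functors are inverse equivalences.
\end{theorem}

\proof For $A=U(\fk)$ and finitely generated objects this is Theorem 5.9 of
Ref.~\cite{bg} (see also Chapter 6 of Ref.~\cite{ja}). Both functors commute
with filtered direct limits, so finite generation can be dropped. They also
carry an action of $A$ to an action of $A$, and the adjunction maps are
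$A$-linear. \qed

\begin{definition}
The category $\cH$ consists of the finitely generated $(U,U_0)$-bimodules on
which the adjoint action of $\fg_0$ is locally finite and semisimple, and on
which the centre of $U_0$ acts locally finitely from the right.
\end{definition}

Since $U$ is a finite $U_0$-module, these are Harish-Chandra bimodules for
$\fg_0$. So they have finite length and are finitely generated over $U_0$ on
either side. A simple one has a right central character. If $\kappa$ is
regular and dominant, Theorem \ref{bg} matches the simple objects of $\cH$
with right central character $\chi_\kappa$ and the modules of $\Irr\cO$ with
weights in $\kappa+P$. The left annihilator $\LAnn X$ is the annihilator of
the corresponding module.

Let $E$ be a finite dimensional semisimple $\fg_0$-module. We make $X\otimes E$
an object of $\cH$ by
$$
u(x\otimes e)=ux\otimes e,\qquad (x\otimes e)a=xa\otimes e-x\otimes ae,
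\qquad u\in U,\; a\in\fg_0 .
$$
The functor $X\mapsto X\otimes E$ is exact and does not change left annihilators
if $E\neq0$. The following argument is due to Vogan \cite{vo2}.

\begin{lemma}\label{order}
Let $X,Y\in\cH$ be simple. Then $\LAnn X\subset\LAnn Y$ if and only if $Y$ is a
composition factor of $X\otimes E$ for some $E$. The weights of $E$ can be taken
to be differences of adjoint weights of $Y$ and $X$.
\end{lemma}

\proof The condition is clearly sufficient. For the converse, let $V\subset X$
be a finite dimensional subspace, stable under the adjoint action, with
$X=VU_0$. The canonical element $\iota\in V\otimes V^*\subset X\otimes V^*$ is
invariant under the adjoint action. So $u\mapsto u\iota$ is a map of bimodules,
and it embeds $U/\LAnn X$ in $X\otimes V^*$. Let $V'\subset Y$ be a nonzero
finite dimensional stable subspace. Then $u\otimes v\mapsto uv$ is a surjective
map of bimodules $(U/\LAnn X)\otimes V'\to Y$. We can take $E=V^*\otimes V'$. \qed

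\begin{lemma}\label{finite}
Let $J$ be a primitive ideal of $U$.

\smallskip
\noindent 1. The set of $L\in\Irr\cO$ with annihilator $J$ is finite and not
empty.

\smallskip
\noindent 2. If $L$ and $L'$ are in this set, there are regular dominant weights
$\kappa,\tilde\kappa$ with $\chi_\kappa=\chi_{\tilde\kappa}$, such that the
weights of $L$ lie in $\kappa+P$ and those of $L'$ in $\tilde\kappa+P$.
\end{lemma}

\proof A simple $\fg$-module is finitely generated over $U_0$. So it has a simple
$\fg_0$-quotient and embeds in the module coinduced from it. By Kostant's theorem
on tensor products, $J$ meets the centre of $U_0$ in an ideal of finite
codimension. Hence $U/J\in\cH$. Since $J$ is prime, it is the left annihilator of
a composition factor $X$ of $U/J$. If $\chi_\kappa$ is the right central character
of $X$, with $\kappa$ dominant, then $X\otimes_{U_0}\Delta(\kappa)\in\cO$ has
annihilator $J$. For the same reason, so does one of its composition factors. This
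is Musson's theorem \cite{mu1}.

Only finitely many simple $N\in\cO(\fg_0)$ are annihilated by $J\cap U_0$. Each $L$
in our set is a quotient of $U\otimes_{U_0}N$ for one of them, so the set is finite.

Finally, the same central characters of $\fg_0$ occur in $L$ and $L'$. So if the
weights of $L$ lie in $\kappa+P$, with $\kappa$ regular and dominant, those of $L'$
lie in $w\cdot\kappa+P$ for some $w\in W$. We take for $\tilde\kappa$ the dominant
conjugate of $w\cdot\kappa$ under its integral Weyl group. \qed

\section{Classification of the primitive ideals\label{classification}}

\subsection{Reduction to Levi subalgebras}

We write
$$
\fg_0=\fz+\fs_1+\cdots+\fs_r,
$$
where $\fz$ is the centre and the $\fs_j$ are semisimple ideals, for instance the
simple ones. Let $\fs_j'$ be the ideal complementary to $\fs_j$, and let $\fl_j$ be
the centralizer of $\fh\cap\fs_j'$ in $\fg$. Its even part is $\fh+\fs_j$. We choose
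$\eta_j\in\fh\cap\fs_j'$ with integer eigenvalues on $\fg$, nonnegative on $\fb_0$,
and with centralizer $\fl_j$. A generic dominant cocharacter of the torus with Lie
algebra $\fh\cap\fs'_j$ has these properties. The parabolic subalgebras defined by
the various $\eta_j$ need not contain a common Borel subalgebra of $\fg$.

\begin{definition}
For $L,L'\in\Irr\cO$ we write $L\sim_jL'$ if the tops $L^{\eta_j}$ and $L'^{\,\eta_j}$
have the same annihilator in $U(\fl_j)$.
\end{definition}

We first explain how the top is seen on a bimodule. Fix $j$ and a regular dominant
weight $\kappa$, with components $\kappa_j$ on $\fs_j$ and $\kappa'$ on $\fs_j'$. If
$X\in\cH$ is annihilated on the right by $\ker\chi_{\kappa'}$, we put
\begin{equation}\label{bar}
\overline X=X\otimes_{U(\fs_j')}\Delta(\kappa').
\end{equation}
This is a $(U,U(\fs_j))$-bimodule, and it does not depend on $\kappa_j$.

\begin{lemma}\label{top}
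1. The functor $X\mapsto\overline X$ is exact. It preserves simplicity and annihilators
in $U\otimes U(\fs_j)^{\mathrm{op}}$, and it commutes with $\otimes E$ for every finite
dimensional $\fs_j$-module $E$.

\smallskip
\noindent 2. Let $X$ be simple with right central character $\chi_\kappa$, and let
$L=X\otimes_{U_0}\Delta(\kappa)$. Then $\eta_j$, acting from the left, has the same
eigenvalues on $\overline X$ and on $L$. The eigenspace $\overline X^{\,\mathrm{top}}$ of
the largest one is a $(U(\fl_j),U(\fs_j))$-bimodule with
$\overline X^{\,\mathrm{top}}\otimes_{U(\fs_j)}\Delta(\kappa_j)=L^{\eta_j}$. Its left
annihilator is $\Ann_{U(\fl_j)}L^{\eta_j}$.
\end{lemma}

\proof For 1 we apply Theorem \ref{bg} with $\fk=\fs_j'$ and
$A=U\otimes U(\fs_j)^{\mathrm{op}}$. The last assertion holds because $\fs'_j$ acts
trivially on $E$. For 2, note that $\eta_j$ acts semisimply on $\overline X$ and that
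$L=\overline X\otimes_{U(\fs_j)}\Delta(\kappa_j)$. We apply Theorem \ref{bg} with
$\fk=\fs_j$ and $A=U(\fl_j)$ to each eigenspace. \qed

\begin{theorem}\label{reduction}
Two modules $L,L'\in\Irr\cO$ have the same annihilator in $U$ if and only if there are
$L_0,\dots,L_r\in\Irr\cO$ such that
$$
L=L_0\sim_1L_1\sim_2\cdots\sim_rL_r=L'.
$$
\end{theorem}

\proof The condition is sufficient by Lemma \ref{lift}. Assume then that $L$ and $L'$
have the same annihilator $J$. Take $\kappa$ and $\tilde\kappa$ as in Lemma \ref{finite},
and let $\chi$ be their central character. Let $\Gamma$ be the set of simple objects of
$\cH$ with left annihilator $J$ and right central character $\chi$. It is finite. For
$X,Y\in\Gamma$ we write $X\to_jY$ if $Y$ is a composition factor of $X\otimes E$ for some
finite dimensional $\fs_j$-module $E$. This relation is reflexive and transitive.

We claim that any $X,Y\in\Gamma$ are joined by a chain in $\Gamma$,
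\begin{equation}\label{chain}
X=X_0\to_1X_1\to_2\cdots\to_rX_r=Y.
\end{equation}
By Lemma \ref{order}, $Y$ is a composition factor of $X\otimes E$ with $E$ irreducible.
The centre $\fz$ acts trivially on $E$, because it has the same right action on $X$ and
$Y$. So $E=E_1\otimes\cdots\otimes E_r$, where $E_j$ is an $\fs_j$-module. By exactness
there are simple bimodules $X_j$, with $X_0=X$ and $X_r=Y$, such that $X_j$ is a
composition factor of $X_{j-1}\otimes E_j$. Their left annihilators increase from $J$ to
$J$, so they all equal $J$. Tensoring with $E_j$ does not affect the right action of
$\fs_j'$. Thus $X_j$ has the right central character of $Y$ on $\fs_1,\dots,\fs_j$, and that
of $X$ on the other summands. Hence $X_j\in\Gamma$, as claimed.

The essential point is that each relation $\to_j$ is {\it symmetric} on $\Gamma$. We prove
this separately in Lemma \ref{symmetric}, and we assume it for the moment.

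We apply (\ref{chain}) to $X=\cL(\Delta(\kappa),L)$ and $Y=\cL(\Delta(\tilde\kappa),L')$. The
weights $\kappa$ and $\tilde\kappa$ agree on $\fz$. Let $\kappa^{(j)}$ be the weight that
agrees with $\tilde\kappa$ on $\fs_1,\dots,\fs_j$ and with $\kappa$ on the other summands. It
is regular and dominant, with central character $\chi$. We put
$$
L_j=X_j\otimes_{U_0}\Delta(\kappa^{(j)})\in\Irr\cO,
$$
so that $L_0=L$ and $L_r=L'$.

Now fix $j$. The weights $\kappa^{(j-1)}$ and $\kappa^{(j)}$ have the same component
$\kappa'$ on $\fs_j'$, and we use it to form $\overline X_{j-1}$ and $\overline X_j$ as in
(\ref{bar}). By Lemma \ref{top}, $\overline X_j$ is a subquotient of
$\overline X_{j-1}\otimes E_j$. The element $\eta_j$ acts only on the first factor of this
tensor product, so the level of $L_j$ is at most that of $L_{j-1}$. By symmetry of $\to_j$
the two levels are equal. Therefore $\overline X_j^{\,\mathrm{top}}$ is a subquotient of
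$\overline X_{j-1}^{\,\mathrm{top}}\otimes E_j$, and
$$
\Ann_{U(\fl_j)}L_{j-1}^{\eta_j}\subset\Ann_{U(\fl_j)}L_j^{\eta_j}.
$$
Symmetry gives the opposite inclusion, so $L_{j-1}\sim_jL_j$. \qed

It remains to prove the symmetry. The use of the Perron--Frobenius theorem in the study of
cells goes back to Ref.~\cite{km}.

\begin{lemma}\label{symmetric}
If $X,Y\in\Gamma$ and $X\to_jY$, then $Y\to_jX$.
\end{lemma}

\proof Since $\Gamma$ is finite, for each $i$ we can choose one $\fs_i$-module $F_i$ such
that the entry
$$
A_i(Z,Z')=[Z\otimes F_i:Z'],\qquad Z,Z'\in\Gamma,
$$
is positive exactly when $Z\to_iZ'$. Let $i\neq k$ and $Z,Z'\in\Gamma$. As in the proof of
(\ref{chain}), a composition factor $Z''$ of $Z\otimes F_i$ with $[Z''\otimes F_k:Z']\neq0$
belongs to $\Gamma$. Hence
$$
(A_iA_k)(Z,Z')=[Z\otimes F_i\otimes F_k:Z'],
$$
and the matrices $A_i$ commute with each other. By (\ref{chain}), all the entries of
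$A=A_1\cdots A_r$ are positive.

By the Perron--Frobenius theorem the spectral radius of $A$ is a simple eigenvalue, with a
left eigenvector $u$ and a right eigenvector $v$ whose entries are positive. Since $A_j$
commutes with $A$, we have $uA_j=cu$ and $A_jv=cv$. The two scalars agree, as one sees by
computing $uA_jv$. Let $S=\{Z\in\Gamma : Y\to_jZ\}$. Then
$$
\sum_{Z\in\Gamma,\,Z'\in S}u_ZA_j(Z,Z')v_{Z'}=c\sum_{Z\in S}u_Zv_Z
=\sum_{Z\in S,\,Z'\in\Gamma}u_ZA_j(Z,Z')v_{Z'} .
$$
By transitivity, only the terms with $Z'\in S$ contribute to the last sum. So the terms with
$Z\notin S$ in the first sum vanish. As $Y\in S$ and $A_j(X,Y)>0$, we conclude that $X\in S$.
\qed

\subsection{The basic classical superalgebras}

Let $\fg$ be basic classical. The roots of $\fl_j$ are the roots of $\fg$ that vanish on
$\fh\cap\fs_j'$. The list of roots \cite{ka} shows that $\fl_j=(\fh\cap\fs_j')\oplus\hat\fs_j$,
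where $\hat\fs_j$ is either $\fs_j$ or an algebra $\fosp_{1|2n}$ with even part $\fs_j$. For the
superalgebras of type II the $\hat\fs_j$ are the following.
$$
\begin{array}{l|l}
\fg&\hat\fs_1,\dots,\hat\fs_r\\ \hline
\fosp_{2m|2n},\; m\geq2&\fso_{2m},\;\fsp_{2n}\\
\fosp_{2m+1|2n}&\fso_{2m+1},\;\fosp_{1|2n}\\
D(2,1;\alpha)&\fsl_2,\;\fsl_2,\;\fsl_2\\
F(4)&\fso_7,\;\fsl_2\\
G(3)&G_2,\;\fosp_{1|2}
\end{array}
$$
The primitive ideals of all these factors are known \cite{jo,bv,mu2}.

Let $\fb_j$ be a Borel subalgebra of $\fg$, with even part $\fb_0$, contained in the parabolic
subalgebra defined by $\eta_j$. Let $\lambda_j(L)$ be the highest weight of $L$ for $\fb_j$. It is
also the highest weight of $L^{\eta_j}$. The weights $\lambda_j(L)$ are computed from one another by
odd reflections \cite{mu3}: when an isotropic simple root $\beta$ is reflected, $\lambda+\rho$ is
unchanged if $(\lambda+\rho,\beta)\neq0$, and it is increased by $\beta$ otherwise. Here $\rho$ is the
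Weyl vector of the Borel subalgebra in use. Theorem \ref{reduction} and Lemma \ref{finite} now give
the classification.

\begin{theorem}\label{basic}
Let $\fg$ be a basic classical Lie superalgebra. The primitive ideals of $U$ are in bijection with
the classes of $\Irr\cO$ under the equivalence relation generated by the following moves, for
$j=1,\dots,r$. Keep the restriction of $\lambda_j(L)$ to $\fh\cap\fs_j'$, and replace its restriction
to $\fh\cap\fs_j$ by a weight that gives the same primitive ideal of $U(\hat\fs_j)$. Two modules in
the same class are related by one move for each $j$, performed in any prescribed order.
\end{theorem}

\begin{example}\label{osp} The supergroups $\mathrm{OSp}_{M|2n}$.\end{example}

Let $m=\lfloor M/2\rfloor$, and normalize $(\epsilon_i,\epsilon_i)=1$, $(\delta_i,\delta_i)=-1$. Each
shuffle $e_1,\dots,e_{m+n}$ of $\epsilon_1,\dots,\epsilon_m$ with $\delta_1,\dots,\delta_n$ defines a
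Borel subalgebra. We write a highest weight $\lambda$ for it as a word. Its $i$-th letter is $\se_a$
if $e_i$ is an $\epsilon$, and $\sd_a$ if $e_i$ is a $\delta$, where $a=(\lambda+\rho,e_i)\in\C$. Two
words give the same primitive ideal if and only if they are related by the following moves.

\smallskip
\noindent 1. On adjacent letters, $\se_a\sd_b\equiv\sd_b\se_a$ for $a\neq b$, and
$\se_a\sd_a\equiv\sd_{a+1}\se_{a+1}$. These are odd reflections and do not change the module.

\smallskip
\noindent 2. In a word ending in $\se_{a_1}\cdots\se_{a_m}$, replace $(a_1,\dots,a_m)$ by another
$\rho$-shifted highest weight giving the same primitive ideal of $U(\fso_M)$.

\smallskip
\noindent 3. In a word ending in $\sd_{b_1}\cdots\sd_{b_n}$, do the same with $(-b_1,\dots,-b_n)$, for
$\fsp_{2n}$ if $M$ is even and for $\fosp_{1|2n}$ if $M$ is odd.

\smallskip
\noindent Moves 2 and 3 are each needed only once.

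For instance, for $\fso_5$ the weights $(\frac12,\frac32)$, $(\frac12,-\frac32)$ and
$(-\frac32,\frac12)$ form one class. So for $\fosp_{5|2}$ the three atypical modules
\begin{eqnarray*}
\sd_{1/2}\,\se_{1/2}\,\se_{3/2}&\equiv&\se_{-1/2}\,\se_{3/2}\,\sd_{-1/2},\\
\sd_{1/2}\,\se_{1/2}\,\se_{-3/2}&\equiv&\se_{-1/2}\,\se_{-3/2}\,\sd_{-1/2},\\
\sd_{1/2}\,\se_{-3/2}\,\se_{1/2}&\equiv&\se_{-3/2}\,\se_{-1/2}\,\sd_{-1/2}
\end{eqnarray*}
have the same annihilator. The final letter $\sd_{-1/2}$ is the trivial module of $\fosp_{1|2}$, so
move 3 adds nothing, and no other highest weight module has this annihilator. The $\fso_5$-weights in
the right hand column do not all give the same ideal of $U(\fso_5)$. Each factor has to be read in its
own Borel subalgebra. \qed

\section{The coadjoint orbit of a primitive ideal\label{orbits}}

A coadjoint orbit of $G$ in the sense of Ref.~\cite{fl} is determined by a point of $\fg_0^*$, and its
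reduced variety is the $G_0$-orbit of that point. So it is enough to name an orbit of $G_0$.

\begin{definition}
For an ideal $I$ of the enveloping algebra of a Lie algebra $\fk$, let $\cV(I)\subset\fk^*$ be the zero
set of the associated graded ideal. For an ideal $J$ of $U$ we put $\cV(J)=\cV(J\cap U_0)$.
\end{definition}

We use two standard facts about a reductive Lie algebra $\fk$. The left and right annihilators of a
finitely generated Harish-Chandra bimodule have the same variety \cite{ja}. The variety of a primitive
ideal is the closure of one nilpotent orbit \cite{jo2}.

\begin{theorem}\label{orbit}
Let $L\in\Irr\cO$. For each $j$, the variety $\cV(\Ann_{U(\fs_j)}L^{\eta_j})$ is the closure of a
nilpotent orbit $\cC_j\subset\fs_j^*$, and
$$
\cV(\Ann_UL)=\overline{\cC_1\times\cdots\times\cC_r}.
$$
\end{theorem}

\proof Let $X=\cL(\Delta(\kappa),L)$, with $\kappa$ regular and dominant and the weights of $L$ in
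$\kappa+P$. Since $X$ is a simple bimodule, its right annihilator $I\subset U_0$ is prime. It contains a
maximal ideal of the centre, so it is primitive. By Duflo's theorem it is then generated by a maximal
ideal of $U(\fz)$ and by the primitive ideals $I_j=I\cap U(\fs_j)$. Hence
$$
\cV(\Ann_UL)=\cV(I)=\cV(I_1)\times\cdots\times\cV(I_r).
$$
By Lemma \ref{top}, $I_j$ is the right annihilator of the simple bimodule $\overline X$. We have
$\overline X=U\,\overline X^{\,\mathrm{top}}$, so $I_j$ is also the right annihilator of
$\overline X^{\,\mathrm{top}}$. The latter is a Harish-Chandra bimodule for $\fs_j$. It has finite
length, because $L^{\eta_j}$ has finite length over $\fs_j$, and its left annihilator is
$\Ann_{U(\fs_j)}L^{\eta_j}$. So this ideal has the same variety as $I_j$. \qed

\begin{observation}\end{observation}
For a basic classical superalgebra, $\cC_j$ is the orbit attached to the simple $\hat\fs_j$-module with
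highest weight $\lambda_j(L)$. It is computed by Ref.~\cite{bv}, together with Ref.~\cite{mu2} when
$\hat\fs_j=\fosp_{1|2n}$. The ideal of $\fosp_{5|2}$ in Example \ref{osp} lies over the subregular orbit
of $\fso_5$. When all the $\cC_j$ are zero we recover the known criterion for $L$ to be finite
dimensional, namely that each $\lambda_j(L)$ be dominant integral for $\hat\fs_j$.

\section{Primitive ideals of the queer supergroups\label{queersection}}

In this section $\fg=\fq_n$, so $\fg_0=\fgl_n$. The modules of $\Irr\cO$ are the $L(\lambda)$ with
$\lambda\in\C^n$, and we regard $\lambda$ as a word. For complex numbers $a,b$ we write $a\succ b$ if
$a-b$ is a positive integer or $a=b=0$. We also use the involution of Gorelik and Grantcharov \cite{gg},
$$
(a,b)^*=\begin{cases}(b,a)&\hbox{if } a+b\neq0,\\ (b-1,a+1)&\hbox{if } a+b=0.\end{cases}
$$

\begin{definition}\label{moves}
Two words are equivalent if they are related by the following moves on consecutive letters and their
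inverses. In (K1) and (K2) the letters $a,b,c$ are congruent modulo $\Z$.

\smallskip
\noindent (K0) $(a,b)\equiv(a,b)^*$, if $a-b\notin\Z$.

\smallskip
\noindent (K1) $(a,b,c)\equiv(a',b',c)$ with $(a',b')=(a,b)^*$, if $a\not\succ b\succ c$ and
$a'\succ b'\not\succ c$.

\smallskip
\noindent (K2) $(a,b,c)\equiv(a,b',c')$ with $(b',c')=(b,c)^*$, if $a\succ b\not\succ c$ and
$a\not\succ b'\succ c'$.

\smallskip
\noindent (K3) $(-1,1,0)\equiv(0,-1,1)$.
\end{definition}

We fix a total order on $\C/\Z$, and call a word {\it sorted} if the classes of its letters are in weakly
increasing order. A sorted word consists of one block for each class $z$ that occurs. By (K0) every word
is equivalent to a sorted one. A {\it row} is a sequence of congruent letters with no two consecutive ones
satisfying $a\succ b$. Let $\nu=(\nu_z)$ be a family of partitions. A sorted word {\it has shape} $\nu$ if,
for every $z$, its $z$-th block is a concatenation of rows of lengths $\nu_{z,1},\nu_{z,2},\dots$, in this
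order. A word may have several shapes. We compare shapes by the dominance order in each component.

\begin{theorem}\label{queer}
The modules $L(\lambda)$ and $L(\mu)$ of $\fq_n$ have the same annihilator if and only if $\lambda$ and
$\mu$ are equivalent.

Among the shapes of the sorted words in an equivalence class there is a largest one, $\pi$, and exactly
one word of the class has shape $\pi$. The variety of the corresponding primitive ideal is the closure of
the nilpotent orbit with Jordan blocks of sizes $\sum_z\pi_{z,1},\ \sum_z\pi_{z,2},\dots$
\end{theorem}

The proof occupies the rest of the section. The only characters that it uses are those of $\fq_2$
\cite{ma}. The module $L(a,b)$ is finite dimensional if and only if $a\succ b$. Otherwise its character
is a positive multiple of the character of
\begin{equation}\label{qtwo}
\Delta(a,b)\oplus\Delta(a-1,b+1)\quad\hbox{if } a+b\neq0,\qquad\quad
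\Delta(a,b)\quad\hbox{if } a+b=0 .
\end{equation}

\subsection{Wall crossing on the right}

Let $\Lambda\subset\C^n$ be a coset of $\Z^n$ consisting of sorted words. Its integral Weyl group
$W_\Lambda$ is the product of the symmetric groups of the blocks. It is generated by the transpositions
$s_i=(i,i+1)$ that it contains. Choose a regular dominant $\kappa\in\Lambda$.

Let $K$ be the free abelian group on the classes $[L(\lambda)]$, $\lambda\in\Lambda$. By Theorem \ref{bg} it
is the Grothendieck group of the objects of $\cH$ with adjoint weights in $\Z^n$ and generalized right
central character $\chi_\kappa$. Since characters with distinct highest weights are independent,
restriction embeds $K$ in the analogous group for $\fgl_n$. On the latter $W_\Lambda$ acts by
$w[\Delta(\nu)]=[\Delta(w\cdot\nu)]$. For a set $I$ of simple reflections of $W_\Lambda$, generating the
subgroup $W_I$, we put
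$$
\theta_I=\sum_{w\in W_I}w,\qquad\theta_s=1+s .
$$

We recall the properties of translation functors, applied here to the right action of $\fg_0$
\cite{bg,ja}. They commute with restriction from $\fg$ to $\fg_0$.

\smallskip
\noindent a. If $E$ has weights in $\Z^n$, the functor that takes $X$ to the $\chi_\kappa$-component of
$X\otimes E$ acts on classes by an element of $\Z[W_\Lambda]$.

\smallskip
\noindent b. Let $\kappa_I\in\Lambda$ be dominant with stabilizer $W_I$. Translation $T$ onto this wall
takes $\cL(\Delta(\kappa),M)$ to $\cL(\Delta(\kappa_I),M)$. If $T'$ is translation out of the wall, then
$T'T$ acts on classes by $\theta_I$, and $TT'$ is a direct sum of $|W_I|$ copies of the identity.

\smallskip
In particular $K$ is stable under $W_\Lambda$. For simple $L$, the class $\theta_I[L]$ is a sum of simple
classes, and the annihilators of these constituents contain $\Ann L$.

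\begin{lemma}\label{independent}
The nonzero elements $\theta_I[L]$, for $L$ simple, are linearly independent. If $\theta_I[L]\neq0$, then
$\theta_I[L]-|W_I|\,[L]$ is a sum of simple classes killed by $\theta_I$.
\end{lemma}

\proof Let $R=\cL(\Delta(\kappa_I),-)$ and let $F$ be its left adjoint. By Theorem \ref{bg}, $R$ is exact
and $RF\cong\mathrm{Id}$. If $Z$ is a nonzero subobject of $RL$, the adjoint map $FZ\to L$ is surjective.
Applying $R$ we get $Z=RL$, so $RL$ is simple or zero. If $RL\cong RL'\neq0$ for distinct simple $L$ and
$L'$, then $FRL$ maps onto $L\oplus L'$. So $RL$ maps onto $RL\oplus RL'$, which is impossible. Since
$T\theta_I[L]=|W_I|\,[RL]$, the first assertion follows. The second follows from the first and from
$\theta_I^2=|W_I|\,\theta_I$. \qed

The next lemma is the analogue of Vogan's operators $T_{\alpha\beta}$ \cite{vo1}.

\begin{lemma}\label{partner}
Let $s,t$ be adjacent simple reflections of $W_\Lambda$, and let $L$ be simple with $\theta_s[L]\neq0$ and
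$\theta_t[L]=0$. Exactly one constituent $L'$ of $\theta_s[L]$ is not killed by $\theta_t$. It is killed by
$\theta_s$, and $L$ is the only constituent of $\theta_t[L']$ not killed by $\theta_s$. Moreover
$\Ann L=\Ann L'$.
\end{lemma}

We call $L$ and $L'$ {\it partners}.

\medskip
\proof The element $\theta_s\theta_t\theta_s-\theta_s=\theta_{\{s,t\}}=\theta_t\theta_s\theta_t-\theta_t$ kills
every class that is killed by $\theta_s$ or by $\theta_t$. By Lemma \ref{independent},
$\theta_s[L]=2[L]+\sum_Mn_M[M]$ with $n_M>0$ and $\theta_s[M]=0$. Hence
$$
\theta_s[L]=\theta_s\theta_t\theta_s[L]=\sum_Mn_M\,\theta_s\theta_t[M].
$$
If $\theta_t[M]\neq0$, then $\theta_t\theta_s\theta_t[M]=\theta_t[M]\neq0$. So $\theta_s\theta_t[M]$ is a nonempty
sum of elements of the independent family of Lemma \ref{independent}. The left hand side is a single element
of that family. Thus there is exactly one such $M$, and it has the stated property. Each of $L$ and $L'$ is a
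constituent of a wall crossing of the other, so their annihilators agree. \qed

A simple $\fgl_n$-module in $\cO(\fgl_n)$ with weights in $\Lambda$ is killed by $\theta_{s_i}$ exactly when it is
locally finite for the $i$-th subalgebra $\fsl_2$. By positivity the same holds for $L(\lambda)$. The locally
finite vectors of $L(\lambda)$ form a submodule, so this can be tested on the top for the $i$-th subalgebra
$\fq_2$. We obtain
\begin{equation}\label{descent}
\theta_{s_i}[L(\lambda)]=0\iff\lambda_i\succ\lambda_{i+1}.
\end{equation}

We will show in Lemma \ref{local} that the pairs of partners are exactly the pairs of words related by one of
the moves (K1), (K2), (K3).

\subsection{Proof of the classification}

We need the classification for $\fgl_n$, due to Joseph and Vogan (see Ref.~\cite{vo1} and Chapters 5 and 7 of
Ref.~\cite{ja}). To a simple $N\in\cO(\fgl_n)$ with weights in $\Lambda$ one attaches a family $Q(N)$ of
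standard tableaux, one for each block. They are the Robinson--Schensted recording tableaux of its
$\rho_0$-shifted highest weight, and they have the following properties.

\smallskip
\noindent (Q1) $Q(N)$ depends only on the right annihilator of $\cL(\Delta(\kappa),N)$.

\smallskip
\noindent (Q2) $\theta_I[N]\neq0$ if and only if $I$ contains no descent of $Q(N)$.

\smallskip
\noindent (Q3) Lemma \ref{partner} holds for $\fgl_n$, and passing to the partner acts on $Q(N)$ by the
corresponding elementary dual equivalence. Any two families of the same shape are connected by such
operations.

\smallskip
\noindent (Q4) If $Q(N)$ has shape $\pi$, then $\cV(\Ann N)$ is the closure of the orbit of Jordan type
$\sum_z\pi_z$.

\medskip
\noindent{\it Proof of Theorem \ref{queer}}. We divide it into four steps.

\smallskip
{\it Step 1. The moves preserve annihilators.} Take an element $\eta$ whose centralizer is
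$\fq_1^{\,i}\times\fq_k\times\fq_1^{\,n-k-i}$. The top of $L(\lambda)$ is, up to multiplicity and parity, the
tensor product of the simple modules of the factors. So its annihilator is determined by theirs. By Lemma
\ref{lift} it is enough to check (K0) for $\fq_2$ and the other moves for $\fq_3$. For $\fq_3$ we use Lemmas
\ref{partner} and \ref{local}.

For (K0), let $a-b\notin\Z$ and $\kappa=(a,b)$, and let $s$ be the transposition. Both $\kappa$ and
$s\cdot\kappa$ are regular and dominant. So
$$
L'=\cL(\Delta(\kappa),L(a,b))\otimes_{U_0}\Delta(s\cdot\kappa)
$$
is simple, has the annihilator of $L(a,b)$, and has weights in $s\cdot\kappa+\Z^2$. The same central characters of
$\fgl_2$ occur in the two modules. Hence the highest weights of the $\fgl_2$-constituents of $L'$ are obtained from
those in (\ref{qtwo}) by $s\cdot(x,y)=(y-1,x+1)$. The largest of them is $(a,b)^*$.

\smallskip
{\it Step 2. The tableaux of a simple module.} For the converse, we may assume by Step 1 that $\lambda$ and $\mu$ are
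sorted. If their annihilators are equal, the same central characters of $\fgl_n$ occur in both modules. So
$\lambda$ and $\mu$ lie in the same coset $\Lambda$. Let $\Gamma$ be the finite set of the $L(\lambda')$,
$\lambda'\in\Lambda$, with a given annihilator $J$. We must show that $\Gamma$ is connected by the partner relation.

For a simple module $L$ of $\fg$ or of $\fg_0$ write $X_L=\cL(\Delta(\kappa),L)$. Let $L\in\Gamma$ and let $N\subset L$
be a simple $\fg_0$-submodule. Since $X_L=UX_N$, we have $\RAnn X_L=\RAnn X_N$. By (Q1) we can define $Q(L)=Q(N)$.
Then (Q4) holds for $L$. Also (Q2) holds for $L$. Indeed, $\theta_I[N]\neq0$ implies $\theta_I[L]\neq0$. Conversely, if
$s\in I$ kills $[N]$ in the sense that $\theta_s[N]=0$, then $N$ is locally finite for the corresponding $\fsl_2$. So is
$L$, and $\theta_I[L]=0$.

We check (Q3) for $L$. Let $L'$ be the partner of $L$, in the notation of Lemma \ref{partner}, and let $N'$ be the
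partner of $N$. The class $[N']$ occurs in the restriction of $\theta_s[L]$, and it is not killed by $\theta_t$. So $N'$
is a $\fg_0$-constituent of $L'$, and $\RAnn X_{L'}\subset\RAnn X_{N'}$. Both ideals are primitive. Both have variety
$\cV(J)$, because partners have equal annihilators. Hence they coincide, and $Q(L')=Q(N')$.

\smallskip
{\it Step 3. A representation of $W_\Lambda$.} Let $\C\Gamma$ be the span of the $[L]$ with $\Ann L\supset J$, modulo the
span of those with $\Ann L\neq J$. It is a $W_\Lambda$-module with basis $\Gamma$.

For a family of partitions $\nu$, let $I(\nu)$ define the standard Young subgroup with consecutive blocks of sizes
$\nu_{z,1},\nu_{z,2},\dots$. We write $\theta_\nu=\theta_{I(\nu)}$ and
$$
\Gamma_\nu=\{L\in\Gamma:\theta_\nu[L]\neq0\}.
$$
By (Q2) and (\ref{descent}), $\Gamma_\nu$ consists of the words of shape $\nu$ in $\Gamma$. By Lemma \ref{independent} the
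elements $\theta_\nu[L]$, $L\in\Gamma_\nu$, form a basis of $\theta_\nu\C\Gamma$. If $L\in\Gamma_\nu$, then $Q(L)$ has no
descent in $I(\nu)$, so its shape dominates $\nu$.

Let $\pi$ be the shape of $Q(L)$ for some $L\in\Gamma$. By (Q3), $L$ is connected by partners to a module whose tableaux are
filled row by row. That module lies in $\Gamma_\pi$.

We claim that $\theta_\pi\C\Gamma$ lies in the isotypic component of the Specht module $S^\pi$. Suppose that $S^\nu$ occurs in
$\C\Gamma$ and that $\theta_\pi S^\nu\neq0$. By Young's rule $\nu$ dominates $\pi$, and $\theta_\nu S^\nu\neq0$. So $\Gamma_\nu$
contains a module, and the shape $\pi'$ of its tableaux dominates $\nu$. By (Q4) we have $\sum_z\pi'_z=\sum_z\pi_z$. Together with
dominance in every component, this forces $\pi'=\nu=\pi$, and the claim follows.

Young's rule also gives $\dim\theta_\pi S^\pi=1$. Hence, for every $x\in\C[W_\Lambda]$, the operator $\theta_\pi x$ acts on
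$\theta_\pi\C\Gamma$ as a scalar. If $\pi'\neq\pi$ is the shape of another $Q(L')$ with $L'\in\Gamma$, then $\theta_{\pi'}x$ acts on
$\theta_\pi\C\Gamma$ as zero.

\smallskip
{\it Step 4. Positivity.} By Lemma \ref{order} there is a module $E$, with weights in $\Z^n$, such that $X_{L'}$ is a composition factor
of $X_L\otimes E$ for all $L,L'\in\Gamma$. By property a, it gives an element $x\in\Z[W_\Lambda]$ that acts on the basis $\Gamma$ by a
matrix with positive entries. Then
$$
\theta_{\pi'}x:\theta_\pi\C\Gamma\longrightarrow\theta_{\pi'}\C\Gamma
$$
also has positive entries in the bases of Step 3. It is not zero, so $\pi'=\pi$. It is then a scalar matrix with all its entries positive,
so it has size one.

Thus all the $Q(L)$, $L\in\Gamma$, have the same shape $\pi$, and $\Gamma_\pi$ has one element. Every element of $\Gamma$ is connected to it by
partners, that is, by the moves (K1), (K2), (K3). If $\Gamma_\nu$ is not empty, then $\pi$ dominates $\nu$. The orbit is given by (Q4). \qed

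We still have to identify the partners.

\begin{lemma}\label{local}
Let $s_i,s_{i+1}\in W_\Lambda$. Two modules are partners for $s_i,s_{i+1}$ if and only if their highest weights are related by one of the moves
(K1), (K2), (K3) in the places $i,i+1,i+2$.
\end{lemma}

\proof We begin with a remark on Levi subalgebras. Let $\fl$ be the centralizer of an element $\eta$ as in Section \ref{bimodules}, and let $s$ be a
simple reflection of $W_\Lambda$ that fixes $\eta$. Expand a character in the characters of the $\Delta(\nu)$. The reflection $s$ preserves
$\nu(\eta)$. So $\theta_s[L]$ has no weights above the level of $L$, and its part at that level is $\theta_s[L^\eta]$. Consequently, if the simple
$\fl$-module of highest weight $\mu$ occurs in $\theta_s[L(\lambda)^\eta]$, then $L(\mu)$ occurs in $\theta_s[L(\lambda)]$. In view of (\ref{descent})
and Lemma \ref{partner}, this reduces the lemma to $n=3$. We write $s=s_1$, $t=s_2$.

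For $\fq_2$, let $a-b\in\Z$, $a\not\succ b$ and $(a',b')=(a,b)^*$ with $a'\succ b'$. By (\ref{qtwo}) the highest weight of $\theta_s[L(a,b)]$ is
$(a',b')$. By the remark, $L(a',b',c)$ occurs in $\theta_s[L(a,b,c)]$. Under the conditions of (K1) it is therefore the partner of $L(a,b,c)$. The same
argument applies to (K2).

Now consider any word $(a,b,c)$ with $a\not\succ b\succ c$. We show that it occurs in a move (K1) or (K2), unless it is $(-1,1,0)$. Put
$(b,c)^*=(c_1,b_1)$. Then $c_1\not\succ b_1$, and $c_1=c$ unless $b+c=0$, in which case $c_1=c-1$. If $a\succ c_1$, then (K2) takes $(a,c_1,b_1)$ to our
word. Otherwise
$$
a\leq c_1\leq c\leq b,\qquad (a,c_1)\neq(0,0),
$$
where the inequalities refer to integer differences. We have $a<b$: if all these numbers were equal, $b\succ c$ would give $b=c=0$ and $c_1=-1$. Let
$(a',b')=(a,b)^*$.

If $a+b\neq0$, then $(a',b')=(b,a)$, so $a'\succ b'$ and $b'\leq c$. We cannot have $b'=c=0$, since this would give $a=c_1=0$. So (K1) applies.

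If $a+b=0$, then $c\neq a$, since otherwise $c_1=a-1$. Hence $b'=a+1\leq c$. This excludes $b=\frac12$, so $b\geq1$ and $a'\succ b'$. Then (K1) applies unless
$b'=c=0$, that is, unless the word is $(-1,1,0)$. This word occurs in neither (K1) nor (K2).

The substitution $(a,b,c)\mapsto(-c,-b,-a)$ exchanges (K1) and (K2). So $(0,-1,1)$ is the only word with $a\succ b\not\succ c$ that occurs in neither move. By
Lemma \ref{partner} the partner relation is a bijection between the two kinds of words. It must therefore match the two remaining ones, and this is (K3). \qed

\begin{observation} The algebras $\mathfrak{sq}_n$ and $\mathfrak{psq}_n$.\end{observation}

Let $\mathfrak{sq}_n\subset\fq_n$ be the ideal of elements with vanishing odd trace. It has codimension $0|1$ and the same even part. Let $L'(\lambda)$ be its simple
module of highest weight $\lambda$. The $\fq_n$-module induced from $L'(\lambda)$ has two $\mathfrak{sq}_n$-composition factors, both equal to $L'(\lambda)$ up to
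parity, and it has $L(\lambda)$ as a quotient. So every $\mathfrak{sq}_n$-composition factor of $L(\lambda)$ is $L'(\lambda)$. The functors $\cL(\Delta(\kappa),-)$ and
$\otimes E$ commute with restriction. By Lemmas \ref{order} and \ref{finite}, we have $\Ann L(\lambda)=\Ann L(\mu)$ if and only if $\Ann L'(\lambda)=\Ann L'(\mu)$.

Theorem \ref{queer} therefore holds for $\mathfrak{sq}_n$. It holds for the simple quotient $\mathfrak{psq}_n$ when we restrict to words with $\sum_i\lambda_i=0$.
With Theorem \ref{basic} and Letzter's result for type I \cite{le}, this covers all the classical simple Lie superalgebras.

\begin{observation} Plactic relations.\end{observation}

On a class $z\notin\frac12\Z$ the moves (K1) and (K2) are Knuth's relations. On the classes $\Z$ and $\frac12+\Z$, after relabelling the letters, (K1), (K2) and (K3)
are Lecouvey's plactic relations of types $B$ and $C$ respectively \cite{lec}, with his contraction relation omitted. This was not used in the proof.

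\end{document}
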